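\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\eps}{\epsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcP}{\mathcal{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}

\title[Entanglement cost of two-way communication]{A Boolean function with superpolynomial entanglement cost in two-way communication}
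\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct partial Boolean functions on $N$-bit inputs which entangled players can compute with $O(\log^2 N)$ qubits of communication, but which need $N^\alpha$ qubits, over any number of rounds, unless the players share more than $2^{N^\alpha}$ ebits. Here $\alpha>0$ is a constant. The proof turns dimension bounds for approximate representations of a group into communication lower bounds. Applied to a non-hyperlinear group, it shows that commuting-operator entanglement can save exponentially more communication than any amount of tensor-product entanglement.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a partial Boolean function of two $N$-bit strings, one given to Alice and one to Bob. In a \emph{protocol} for $f$, the players exchange qubits for any number of rounds, and must output the correct value with probability at least $2/3$ on every input in the domain. Local computation and public randomness are free. The players may also share an entangled state which does not depend on the inputs. They \emph{use at most $E$ ebits} if this state has Schmidt rank at most $2^E$.

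\begin{defn}
Let $Q(f;E)$ be the least number of qubits exchanged by a protocol for $f$ using at most $E$ ebits, and let $Q^*(f)=\min_E Q(f;E)$.
\end{defn}

By Newman's theorem \cite{Ne91}, a classical protocol needs only $O(\log N)$ shared random bits. The corresponding question for entanglement is a long-standing one: how large must $E$ be before $Q(f;E)$ is comparable to $Q^*(f)$? See \cite{BW01,JRS05,CH19}, and the account in \cite{AG23}. It is known that entanglement cannot be reduced by a black-box argument \cite{JRS05}, that it can be taken to consist of EPR pairs \cite{CH19}, and that it can be removed at the price of $2^{O(Q^*(f))}$ bits of communication \cite{SZ08}. Trade-offs between entanglement and communication for relations appear in \cite{Ga08,HLM25}. For partial functions, Arunachalam and Girish \cite{AG23} prove trade-offs against classical two-way protocols and quantum simultaneous protocols. Recently Anselm, Kundu, Lalonde, and Nayak \cite{AKLN26} showed that entanglement can exponentially reduce the one-way quantum communication of a total function. The efficient protocols in all of these separations use at most polynomially many ebits in $N$. Far larger amounts are needed for some non-local games \cite{JNVWY20}, but those are tasks with no communication and with outputs on both sides.

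We show that polynomially many ebits are not enough for Boolean functions, even if we allow interaction and an exponential increase in communication.

\begin{thm}\label{T:main}
There is a constant $\alpha>0$ and, for infinitely many $N$, a partial Boolean function $f$ on $N$-bit inputs such that
\[
Q^*(f)=O(\log^2N)\qquad\text{and}\qquad Q\big(f;2^{N^\alpha}\big)\geq N^\alpha .
\]
The upper bound is achieved by a single message from Alice to Bob.
\end{thm}

By \cite{SZ08}, the gap in communication can never be more than exponential. We make no attempt to optimize $\alpha$.

The proof starts from an idea of Slofstra \cite{Sl18}. He places a large Clifford group, whose approximate representations have exponential dimension, inside a group where a shift and a dilation give every Clifford generator a short name. A few relations then force a large dimension. We use the same idea to make the players' inputs much shorter than the entanglement needed to act on them. The dimension bound in \cite{Sl18} corresponds to only polynomially many ebits, so we replace the Clifford relations by relations coming from the quantum low-degree test, as in \cite{NV18,CVY23}. This gives finite groups with a doubly exponential dimension bound.

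Most of the work lies in passing from groups to communication. We use a version of the hidden matching problem \cite{GKKRW07} in which the edges are labelled by group elements. Bob holds many labelled matchings, and must decide whether one of them fits Alice's input. He cannot profit from interaction unless he can first locate the right matching. To prevent this, we scramble the labels with random matrices over $\F_3$. Like the Grassmann test \cite{KMS17}, this step uses subspaces in place of subsets to remove low-degree correlations.

The reduction also applies to infinite groups. In a \emph{commuting-operator protocol}, the players share a unit vector in a single Hilbert space, and act on it through two commuting operator algebras. Workspaces and messages are as before. Let $Q^{co}(f)$ be the communication cost in this model. Non-hyperlinear groups were constructed in the recent preprint \cite{ALT26}, and any such group settles the analogue of Tsirelson's problem for communication complexity:

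\begin{cor}\label{C:main}
Given a non-hyperlinear group, there is a constant $\alpha>0$ and, for infinitely many $N$, a partial Boolean function $f$ on $N$-bit inputs such that $Q^{co}(f)=O(\log^2N)$ and $Q^*(f)\geq N^\alpha$.
\end{cor}

Theorem \ref{T:main} does not depend on the existence of non-hyperlinear groups. Section \ref{S:construction} describes the groups, the function, and the efficient protocol. Section \ref{S:proof} contains the lower bound, and ends with the proofs of Theorem \ref{T:main} and Corollary \ref{C:main}.

\section{The construction}\label{S:construction}

Let $\tau$ be the normalized trace on $M_d=M_d(\C)$. For a matrix, or a random matrix, put $\norm{X}_p=(\E\,\tau|X|^p)^{1/p}$, and let $\norm{X}_\infty$ be the maximum operator norm. Averages are uniform unless stated otherwise, and $K$ denotes various absolute constants.

Let $\Gamma$ be a group with a central element $J$ of order two. A finite set $S\subseteq\Gamma$ is \emph{admissible} if $1\in S=S^{-1}=JS$ and $|S|\geq4$. A matrix-valued function $F$ on $S$ or on $S^{-1}S$ is \emph{odd} if $F(Jg)=-F(g)$. We use the following variant of the hyperlinear profile of \cite{SV17}.

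\begin{defn}
Let $\Delta(S,\eps)\in\mathbb{N}\cup\{\infty\}$ be the least $d$ for which there is an odd map $\psi:S\to U(d)$ with $\norm{\psi(g)\psi(h)-\psi(gh)}_2\leq\eps$ whenever $g,h,gh\in S$.
\end{defn}

\subsection{The groups}
Fix a large integer $m$. Let $q$ be the least power of two above $m^{K_0+2}$, where $K_0$ is an absolute constant chosen in Section \ref{S:profile}. Write $\F=\F_q$, and let $\Tr:\F\to\F_2$ be the field trace. Let $\mcP$ be the space of multilinear polynomials in $m$ variables over $\F$. Its dual $V$ has dimension $2^m$, and is spanned by the evaluations $e_u$, $u\in\F^m$. There is a non-degenerate bilinear form on $V$ with
\[
\langle e_u,e_v\rangle=\prod_{j=1}^m(u_j-v_j).
\]
For $m=1$ this is the determinant form, and in general it is the $m$th tensor power of that form. Let $\mcH$ be the Pauli group generated by a central involution $J$ and two copies $X(V)$, $Z(V)$ of the additive group of $V$, subject to
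\[
X(\xi)Z(\zeta)=J^{\Tr\langle\xi,\zeta\rangle}Z(\zeta)X(\xi).
\]
The group $\Aff(\F)^m$ acts on $\F^m$ by shifts and dilations of the coordinates. It acts linearly on $V$ by $ge_u=e_{gu}$, and this multiplies the form by the product $\det g$ of the dilation factors. So it acts on $\mcH$ by $X(\xi)\mapsto X(g\xi)$ and $Z(\zeta)\mapsto Z((\det g)^{-1}g\zeta)$. We set
\[
\Gamma_m=\mcH\rtimes\Aff(\F)^m .
\]

As generators we take $J$, the elements $x_\alpha=X(\alpha e_0)$ and $z_\alpha=Z(\alpha e_0)$ for $\alpha\in\F$, and the elements of the $m$ factors $\Aff(\F)$. For $g\in\Aff(\F)^m$, let $[g]$ be the word $g_1\cdots g_m$. If $T_u$ is the shift by $u$, then the words
\[
x_{u,\alpha}=[T_u]\,x_\alpha\,[T_{-u}]\qquad\text{and}\qquad z_{u,\alpha}=[T_u]\,z_\alpha\,[T_{-u}]
\]
have length $2m+1$, and represent $X(\alpha e_u)$ and $Z(\alpha e_u)$. Let $\delta_j$ be the $j$th unit vector and $\mathbf 1$ the all-ones vector of $\F^m$. The following relations hold in $\Gamma_m$.
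\begin{enumerate}
\item The multiplication table of each factor $\Aff(\F)$, and the commutation of elements from different factors.
\item $x_\alpha x_\beta=x_{\alpha+\beta}$ and $z_\alpha z_\beta=z_{\alpha+\beta}$. Also $gx_\alpha=x_\alpha g$ and $gz_\alpha=z_{\alpha/\lambda}g$ if $g$ dilates one coordinate by $\lambda$.
\item $x_{0,\alpha}$ commutes with $x_{v,\beta}$ if $v$ is the indicator vector of an interval in $[m]$, and $x_{\lambda\delta_j,\alpha}=x_{0,(1-\lambda)\alpha}\,x_{\delta_j,\lambda\alpha}$. The same holds with $z$ in place of $x$.
\item $x_{0,\alpha}\,z_{\mathbf 1,\beta}=J^{\Tr(\alpha\beta)}z_{\mathbf 1,\beta}\,x_{0,\alpha}$.
\end{enumerate}
There are $m^{O(1)}$ relations, each of length $O(m)$. Let $S_m$ be the smallest admissible set containing the generators and all prefixes of both sides of each relation.

\begin{prop}\label{P:profile}
There is an integer $K_1$ such that $|S_m|\leq m^{K_1}$ and $\Delta(S_m,m^{-K_1})\geq2^{2^m}$ for all large $m$.
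\end{prop}

\subsection{The function}\label{S:function}
Now let $(\Gamma,J)$ be arbitrary, let $S$ be admissible, and let $n\geq|S|$ be larger than a suitable absolute constant. Put $k=n^{\kappa+9}$, where $\kappa$ is the absolute constant from Lemma \ref{L:base}. Set
\[
R=\F_3[\Gamma]/(1+J),\qquad G=\GL_k(R),\qquad L=\GL_k(\F_3)\leq G .
\]
Choose a lift $\tilde\gamma\in\Gamma$ of each $\gamma\in\Gamma/\langle J\rangle$. These lifts form a basis of $R$ over $\F_3$, and $J=-1$ in $R$. Let $\mcA=S^k\times L$. We regard $a=(g,v)\in\mcA$ as a name for $\diag(g)v\in G$. If $b=(g',v')$, then
\[
a^{-1}b=v^{-1}\diag(h)\,v',\qquad\text{where } h=(g_\ell^{-1}g'_\ell)_{\ell\in[k]} .
\]

Let $\Lambda$ be the image of $S^{-1}S$ in $\Gamma/\langle J\rangle$, so that $2\leq|\Lambda|\leq n^2$. For $\gamma\in\Lambda$, let $W_\gamma(h)\subseteq\F_3^k$ be spanned by the coordinates $\ell$ for which $h_\ell$ maps to $\gamma$. The \emph{type} of $h$ is $(\dim W_\gamma(h))_{\gamma\in\Lambda}$. For random $g,g'$, a Chernoff bound shows that with probability at least $1/2$,
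\begin{equation}\label{E:type}
\dim W_\gamma(h)\geq k/(2n^2)\qquad\text{for all }\gamma\in\Lambda .
\end{equation}
Fix a type which satisfies \eqref{E:type} and has probability $\omega\geq\frac12(k+1)^{-n^2}$. The set of \emph{labels} is the double coset $Y=L\diag(h)L$, where $h$ has this type. It does not depend on $h$, because $L$ contains the signed permutation matrices. In the expansion $a^{-1}b=\sum_\gamma\tilde\gamma M_\gamma$, with $M_\gamma$ a matrix over $\F_3$, the rank of $M_\gamma$ is $\dim W_\gamma(h)$. Hence $a^{-1}b\in Y$ exactly when $h$ has the chosen type.

Alice's input is $x=(a_1,\ldots,a_{2n},b_1,\ldots,b_n)\in\mcA^{3n}$. For $t\in[n]$, put
\[
y^t(x)=\big(a_{j+t}^{-1}b_j\big)_{j\in[n]} .
\]
A \emph{test} is a pair $(t,y)\in[n]\times Y^n$. It \emph{matches} $x$ if $y=y^t(x)$, and \emph{misses} $x$ if $y$ and $y^t(x)$ differ in every coordinate. Bob's input is a list of $n$ tests, each of which is promised to match or miss $x$. The function $f_{S,n}$ equals $1$ if some test matches, and $0$ otherwise. Since $|Y|\leq|\mcA|^2$, the inputs can be encoded by $N=k^3$ bits.

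\begin{lemma}\label{L:upper}
The function $f_{S,n}$ has a commuting-operator protocol with one message of $O(\log^2n)$ qubits. If $\Gamma$ is finite, then a finite-dimensional maximally entangled state can be used.
\end{lemma}
\begin{proof}
We need commuting unitary representations $\varrho$ and $\lambda$ of $G$, for Alice and Bob respectively, and a unit vector $\Phi$, with $\varrho(g)\Phi=\lambda(g^{-1})\Phi$ and $\langle\Phi,\lambda(g)\Phi\rangle=0$ for $g\neq1$. In general, take the right and left regular representations on $\ell^2(G)$, with $\Phi$ the basis vector at $1$. If $\Gamma$ is finite then so is $G$. In that case, take the maximally entangled state in $\C^G\otimes\C^G$, with the left regular representation on each factor.

Using an index register with basis $\{|i\rangle\}_{i\in[2n]}\cup\{|j'\rangle\}_{j\in[n]}$, Alice prepares
\[
\frac1{\sqrt{3n}}\Big(\sum_i|i\rangle\otimes\varrho(a_i)\Phi+\sum_j|j'\rangle\otimes\varrho(b_j)\Phi\Big)
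\]
and sends the index register to Bob. For a test $(t,y)$, Bob can measure $O+O^*$, where $O=\sum_j|j+t\rangle\langle j'|\otimes\lambda(y_j)$. This observable has norm one, and its expectation is
\[
\frac2{3n}\sum_j\operatorname{Re}\big\langle\Phi,\lambda(a_{j+t}\,y_j\,b_j^{-1})\Phi\big\rangle .
\]
This is $2/3$ for a match and $0$ for a miss. With $O(\log n)$ copies of the state, a two-outcome projective measurement therefore classifies any one test with error at most $n^{-4}$. As in \cite{Aa05}, Bob performs all $n$ measurements on the same copies. The projection onto each correct outcome moves the initial state by at most $n^{-2}$. So all outcomes are correct with probability at least $(1-1/n)^2$.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{S:proof}

After proving Proposition \ref{P:profile}, we will establish the following bound.

\begin{prop}\label{P:lower}
If $2^{E+N}<\Delta(S,1/n)$, then $Q(f_{S,n};E)=\Omega(n^{1/18})$, with an absolute implied constant.
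\end{prop}

\subsection{Approximate representations of $\Gamma_m$}\label{S:profile}
We use the main theorem of Ji, Natarajan, Vidick, Wright, and Yuen \cite{JNVWY22}, for the base code of affine functions $\F\to\F$. A \emph{subcube} of $\F^m$ is obtained by fixing an initial or final segment of the coordinates. For projective measurements $\{A_a\}$ and $\{B_b\}$ on $\C^d$, the pair of outcomes $(a,b)$ is assigned probability $\tau(A_aB_b)$.

\begin{thm}[\cite{JNVWY22}]\label{T:tensor}
For every $\eta>0$ there is a $K_0$ such that the following holds for $m\geq K_0$ and $q\geq m^{K_0}$. Suppose we have projective measurements on $\C^d$: $A^u$ with outcomes in $\F$ for each point $u$; $B^\ell$ with outcomes the affine functions on $\ell$, for each axis-parallel line $\ell$; and $P^{u,v}$ with outcomes in $\F^2$ for each pair of points. Suppose each of the following events has probability at least $1-m^{-K_0}$:
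\begin{itemize}
\item $B^\ell$ agrees with $A^u$, for random $\ell$ and $u\in\ell$;
\item $P^{u,v}$ agrees with $A^u$ (respectively $A^v$), for random $u,v$ in any given subcube.
\end{itemize}
Then there is a projective measurement $\{G_c\}_{c\in\mcP}$ on $\C^d$ with $\E_u\sum_c\tau(G_cA^u_{c(u)})\geq1-\eta$.
\end{thm}

We fix a small absolute $\eta$, which determines $K_0$. The last step of the next proof is the spectral gap argument of de la Salle \cite{dlS22}.

\begin{proof}[Proof of Proposition \ref{P:profile}]
The bound on $|S_m|$ is clear. Let $\psi:S_m\to U(d)$ be as in the definition of $\Delta(S_m,\eps)$, with $\eps=m^{-K_1}$. Extend $\psi$ multiplicatively to words in the generators, and drop it from the notation. Write $\approx$ for equality up to $m^{O(1)}\eps$ in $\norm{\cdot}_2$, where the exponent does not depend on $K_1$. Then $J\approx-1$, and relations (1)--(4) hold up to $\approx$.

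By (1), $[g][g']\approx[gg']$. We have $gT_u=T_{gu}g_0$, where $g_0$ is the linear part of $g$. So (2) gives
\[
[g]\,x_{u,\alpha}\,[g]^{-1}\approx x_{gu,\alpha},\qquad [g]\,z_{u,\alpha}\,[g]^{-1}\approx z_{gu,\alpha/\det g}.
\]
Conjugating (2)--(4), we get the following statements, and the analogues of (i)--(iii) for $z$.
\begin{enumerate}
\item[(i)] $x_{u,\alpha}x_{u,\beta}\approx x_{u,\alpha+\beta}$.
\item[(ii)] $x_{u,\alpha}x_{v,\beta}\approx x_{v,\beta}x_{u,\alpha}$ if the coordinates where $u$ and $v$ differ form an interval.
\item[(iii)] $x_{u+\lambda\delta_j,\alpha}\approx x_{u,(1-\lambda)\alpha}\,x_{u+\delta_j,\lambda\alpha}$.
\item[(iv)] $x_{u,\alpha}z_{v,\beta}\approx(-1)^{\Tr\langle\alpha e_u,\beta e_v\rangle}z_{v,\beta}x_{u,\alpha}$ if $u$ and $v$ differ in every coordinate.
\end{enumerate}

Suppose $s$ unitaries square to $1$ and commute, up to error $\eps'$. Then they are within $K^s\eps'$ of commuting self-adjoint unitaries. To see this, correct them one at a time: average the next one under conjugation by the group generated by those already corrected, and take the sign of its real part. The $i$th error is at most a constant times $i\eps'$ plus the earlier errors.

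For $s\leq2\log_2q$ we have $K^s=m^{O(1)}$. So there are exact representations of $\F$ at each point, and of $\F^2$ at each axis-parallel line and each pair as in (ii), which agree up to $\approx$ with the corresponding operators $x_{u,\alpha}$. Let $A^u$, $B^\ell$, $P^{u,v}$ be their spectral measurements, and choose $P^{u,v}$ arbitrarily for the other pairs. A random pair in a subcube satisfies the condition in (ii) with probability at least $1-m/q$. The spectral measurements of two representations $U,U'$ of $\F$ disagree with probability $\frac12\E_\alpha\norm{U(\alpha)-U'(\alpha)}_2^2$. Thus Theorem \ref{T:tensor} applies when $K_1$ is large.

The formula $U(\xi)=\sum_c(-1)^{\Tr\xi(c)}G_c$ now defines a representation of $V$ with $\E_{u,\alpha}\norm{U(\alpha e_u)-x_{u,\alpha}}_2^2=O(\eta)$. In the same way we get a representation $U'$ for the operators $z_{u,\alpha}$. By (iv),
\[
\Theta(\xi,\zeta):=\big\|U(\xi)U'(\zeta)-(-1)^{\Tr\langle\xi,\zeta\rangle}U'(\zeta)U(\xi)\big\|_2^2
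\]
has mean $O(\eta)$ when $\xi=\alpha e_u$ and $\zeta=\beta e_v$ are random. For fixed $\zeta$, it is the squared displacement of $U'(\zeta)$ under the representation
\[
\pi_\zeta(\xi)M=(-1)^{\Tr\langle\xi,\zeta\rangle}U(\xi)MU(\xi)
\]
of $V$ on $M_d$. The character of $V$ given by a non-zero $c\in\mcP$ has mean $\Pr[c(u)=0]\leq m/q\leq1/2$ on $\alpha e_u$. So making $\xi$ uniform in $V$ at most doubles the mean of $\Theta$. We can then do the same for $\zeta$. For small $\eta$, we conclude that $\Theta$ has mean at most $1$ on $V\times V$.

If $\pi_\zeta$ has no invariant vector, then $\E_\xi\Theta(\xi,\zeta)=2$. Hence at least half of the characters $\xi\mapsto(-1)^{\Tr\langle\xi,\zeta\rangle}$ occur in the conjugation action of $U$ on $M_d$. These characters are distinct, so $d^2\geq q^{2^m}/2$ and $d\geq2^{2^m}$.
\end{proof}

\subsection{Functions of one label}
We return to the setting of Section \ref{S:function}, and write $\Delta=\Delta(S,1/n)$. For an $M_d$-valued function $F$ on a product $A\times B$ of finite sets, define
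\[
\norm{F}_\square^4=\E_{a,a'}\norm{\E_bF(a,b)F(a',b)^*}_2^2=\E_{b,b'}\norm{\E_aF(a,b)^*F(a,b')}_2^2 .
\]
This is a version of the norm used by Gowers and Hatami \cite{GH17}. It equals the Schatten $4$-norm of the block matrix $(|A||B|)^{-1/2}(F(a,b))_{a,b}$, with respect to $\tr\otimes\tau$. H\"older's inequality gives $\norm{F}_\square\leq\norm{F}_4$. A function $F$ on group elements is identified with the function $(a,b)\mapsto F(a^{-1}b)$.

\begin{lemma}\label{L:base}
There is an absolute positive integer $\kappa$ such that, if $d<\Delta$ and $F:S^{-1}S\to M_d$ is odd, then $\norm{F}_\square^4\leq(1-n^{-\kappa})\norm{F}_4^4$ on $S\times S$.
\end{lemma}
\begin{proof}
Suppose $\norm{F}_4=1$ and $\norm{F}_\square^4\geq1-\delta$. Call a quantity \emph{small} if it is at most $n^{O(1)}\delta^{\Omega(1)}$, and write $\approx$ for a small difference in $\norm{\cdot}_2$. Put $F_{ab}=F(a^{-1}b)$. Then
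\[
\E\norm{F_{ab}F_{a'b}^*-F_{ab'}F_{a'b'}^*}_2^2\leq2\norm{F}_4^4-2\norm{F}_\square^4\leq2\delta .
\]
So $F_{ab}F_{a'b}^*\approx F_{ab'}F_{a'b'}^*$ for all $a,a',b,b'\in S$. Similarly $F_{ab}^*F_{ab'}\approx F_{a'b}^*F_{a'b'}$. After multiplying $F$ by a unitary, we may assume $M:=F(1)\geq0$. Then $F_{ab}F_{ab}^*\approx F_{aa}F_{aa}^*=M^2$, so $1-\norm{M^2}_2$ is small in absolute value. For $g,h,gh\in S$, the same relations give
\[
F(g)F(g)^*\approx M^2\approx F(g)^*F(g),\qquad F(g)M\approx F(gh)F(h)^* .
\]
Write $F(g)=u_g|F(g)|$, with $u_g$ unitary and odd in $g$. The inequality $\norm{A-B}_4^2\leq\norm{A^2-B^2}_2$ for $A,B\geq0$ \cite[Theorem X.1.3]{Bh97} shows that $\norm{F(g)-u_gM}_4$ is small. Therefore
\[
u_gM^2u_g^*\approx M^2,\qquad (u_g-u_{gh}u_h^*)M^2\approx0 .
\]

We round as in \cite{SV17}. For $A,B\geq0$, Connes' inequality \cite[Lemma 1.2.6]{Co76} states that
\[
\int_0^\infty\norm{1_{>\lambda}(A^2)-1_{>\lambda}(B^2)}_2^2d\lambda\leq\norm{A-B}_2\norm{A+B}_2 .
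\]
Put $P_\lambda=1_{>\lambda}(M^4)$, so that $\int P_\lambda\,d\lambda=M^4$. Then the integral over $\lambda$ of
\[
\sum_{g\in S}\norm{[u_g,P_\lambda]}_2^2+\sum_{g,h,gh\in S}\norm{(u_g-u_{gh}u_h^*)P_\lambda}_2^2
\]
is small, while $\int\tau(P_\lambda)\,d\lambda=\norm{M^2}_2^2$. So for some $P=P_\lambda\neq0$, this sum is at most a small multiple of $\tau(P)$. Let $\psi(g)$ be a unitary part of $Pu_gP$ on the range of $P$, chosen to be odd in $g$. Then $\norm{\psi(g)-u_gP}_2\leq2\norm{[u_g,P]}_2$. Hence $\psi(g)\psi(h)-\psi(gh)$ is small in the normalized norm on the range of $P$. If $\delta=n^{-\kappa}$ with $\kappa$ large, this gives $\Delta\leq d$, a contradiction.
\end{proof}

To amplify this gap we need two estimates for general linear groups. They combine bounded generation with Fourier analysis on abelian subgroups, in the manner of \cite{Sh99}. In a unitary representation, let $P_H$ denote the projection onto the $H$-invariant vectors.

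\begin{lemma}\label{L:gl}
\begin{enumerate}
\item[(a)] Let $\F_3^k=\bigoplus_\gamma W_\gamma$ be a decomposition into at least two coordinate subspaces, and let $C=\prod_\gamma\GL(W_\gamma)$. Let $H=\GL(W')$, where $W'$ is a coordinate subspace with $\dim(W'\cap W_\gamma)\geq e\geq1$ for all $\gamma$. If $\xi$ is a $C$-invariant vector in a unitary representation of $L$, and $P_L\xi=0$, then $\norm{P_H\xi}\leq Kk^63^{-e/2}\norm{\xi}$.
\item[(b)] Let $\chi$ be the normalized character of a non-trivial irreducible representation of $\GL_e(\F_3)$, $e\geq2$. Let $z$ be a diagonal sign matrix whose entries are independently $-1$ with probability $\theta\leq1/2$. Then $0\leq\E\chi(z)\leq Ke^4(1-2\theta/3)^{\lfloor e/2\rfloor}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\gamma\neq\gamma'$, let $U_{\gamma\gamma'}=1+\Hom(W_{\gamma'},W_\gamma)$. Every element of $\SL_k(\F_3)$ is a product of at most $2k^2$ elementary matrices. Each of these lies in some $U_{\gamma\gamma'}$, or is a commutator of two elements of such groups. Bounding the displacement of a vector $\eta$ and averaging over $\SL_k(\F_3)$, we get
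\begin{equation}\label{E:gap}
\norm{\eta-P_{\SL}\eta}\leq16k^2\max_{U=U_{\gamma\gamma'}}\norm{(1-P_U)\eta}.
\end{equation}
The characters of $U_{\gamma\gamma'}$ are indexed by matrices $M$, on which $C$ acts by row and column operations. We will also use that a random non-zero vector over $\F_3$ vanishes on $s$ given coordinates with probability at most $3^{-s}$.

(a) Since $C\cdot\SL_k(\F_3)=L$, we have $P_{\SL}\xi=0$. Let $A$ be the average of the projections $P_{U_{\gamma\gamma'}}$. It commutes with $C$, and \eqref{E:gap} gives $1-A\geq(256k^6)^{-1}$ on $\ker P_{\SL}$. So $\xi=(1-A)\eta$, where $\eta$ is $C$-invariant and $\norm{\eta}\leq256k^6\norm{\xi}$.

For $U=U_{\gamma\gamma'}$, decompose $\eta=\sum_M\eta_M$ according to the characters of $U$. The norms $\norm{\eta_M}$ are constant on $C$-orbits. A character is trivial on $U\cap H$ only if a fixed $e\times e$ block of $M$ vanishes. By a random column operation followed by a random row operation, this happens for at most a fraction $2\cdot3^{-e}$ of each non-zero orbit. Thus
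\[
\norm{P_H(1-P_U)\eta}^2\leq\norm{P_{U\cap H}(1-P_U)\eta}^2\leq2\cdot3^{-e}\norm{\eta}^2 .
\]
Averaging over $U$ proves (a).

(b) Call the representation $\pi$. If $\pi$ is trivial on $\SL_e(\F_3)$, then $\pi=\det$ and $\E\chi(z)=(1-2\theta)^e$. Otherwise $P_{\SL}=0$. Split $\F_3^e=W_1\oplus W_2$ into coordinate subspaces of dimension at least $\lfloor e/2\rfloor$, and write $z=z_1z_2$ accordingly. Then $T=\E\pi(z)$ is the product of the commuting positive contractions $\E\pi(z_1)$ and $\E\pi(z_2)$. These commute with $P_U$ for $U=U_{12},U_{21}$.

The operator $\pi(z_1)$ permutes the character spaces of $U$, whose dimensions are constant on $\GL(W_1)$-orbits. If $z_1$ has $s$ minus signs, it fixes $M$ only if $s$ given rows (or columns) of $M$ vanish. This happens for at most a fraction $3^{-s}$ of each non-zero orbit. Therefore
\[
\big\|(1-P_U)T^{1/2}\big\|_2^2\leq\E\,\tau\big(\pi(z_1)(1-P_U)\big)\leq\E\,3^{-s}\leq(1-2\theta/3)^{\lfloor e/2\rfloor}.
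\]
Apply \eqref{E:gap} to the vector $T^{1/2}$, with $\GL_e(\F_3)$ acting by left multiplication. Since $\|T^{1/2}\|_2^2=\E\chi(z)$, this proves (b).
\end{proof}

We can now show that no low-dimensional function of a label has noticeable box norm.

\begin{lemma}\label{L:label}
Suppose $dn^k<\Delta$. Let $F:Y\to M_d$ have mean zero and $\norm{F}_\infty\leq1$, and extend it by zero outside $Y$. Then $\norm{F}_\square\leq2^{-n^5}$ on $\mcA\times\mcA$.
\end{lemma}
\begin{proof}
For $h$ of the chosen type, let $C(h)=\prod_\gamma\GL(W_\gamma(h))$. This group is normalized by $\diag(h)$. For $y=v^{-1}\diag(h)v'$, set
\[
F'(y)=\E_{c\in C(h)}F\big(v^{-1}\diag(h)\,c\,v'\big).
\]
This depends only on $y$. Indeed, if $y=\sum\tilde\gamma M_\gamma$, then $v'^{-1}W_\gamma(h)=\bigcap_{\gamma'\neq\gamma}\ker M_{\gamma'}$, so $y$ determines the group $v'^{-1}C(h)v'$. Put
\[
F_1=F-F',\qquad F_3(y)=\E_{u\in L}F'(uy),\qquad F_2=F'-F_3 .
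\]
These functions are bounded by $2$, and their sum is $F$. We bound each in turn.

\emph{The function $F_1$.} Fix $v,v'$, and let $\phi(h)=F_1(v^{-1}\diag(h)v')$, viewed on $S^k\times S^k$. Write $\phi=\sum_{T\subseteq[k]}\phi_T$, where $\phi_T$ is odd in the coordinates in $T$ and invariant under $J$ in the others. Form the block matrix of $\phi_T$ one coordinate at a time, absorbing the coordinates already treated into the matrix entries. These entries have size at most $dn^k<\Delta$. At each coordinate we apply Lemma \ref{L:base} if it lies in $T$, and $\norm{\cdot}_\square\leq\norm{\cdot}_4$ otherwise. Both inequalities are unaffected by rescaling the trace. With $\theta=n^{-\kappa}/2$, this gives
\[
\norm{\phi_T}_\square^4\leq(1-2\theta)^{|T|}\norm{\phi_T}_4^4\leq4(1-2\theta)^{|T|}\norm{\phi_T}_2^2 .
\]
The block matrix of $\phi_T$ is supported, on both sides, on functions which transform by the character of $\langle J\rangle^k$ indexed by $T$. These subspaces are orthogonal for different $T$. Hence
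\[
\norm{\phi}_\square^4=\sum_T\norm{\phi_T}_\square^4\leq4\,\E_{h,z}\,\tau\big(\phi(h)^*\phi(hz)\big),
\]
where $h=g^{-1}g'$, and the entries of $z$ are independently $J$ with probability $\theta$ and $1$ otherwise. By H\"older's inequality, $\norm{F_1}_\square^4$ is at most the average of $\norm{\phi}_\square^4$ over $v,v'$.

Now fix $h$ of the chosen type, and average over $v,v'$ first. Write $\diag(h)=D\sigma$, where $D$ is the diagonal matrix of lifts $\tilde\gamma$ and $\sigma$ is a sign matrix. We absorb $\sigma$ into $v'$, and put $\xi(v,v')=F_1(v^{-1}Dv')$. Let $\pi$ be the representation of $C(h)$ on $L^2(L\times L;M_d)$ by left translation in $v'$. The average in question is $\E_z\langle\xi,\pi(z)\xi\rangle$. As $D$ commutes with $C(h)$, we have $\xi(cv,cv')=\xi(v,v')$. So $\langle\xi,\pi(z)\xi\rangle$ is unchanged if $z$ is conjugated in $C(h)$, and consequently
\[
\E_z\langle\xi,\pi(z)\xi\rangle=\sum_\chi\norm{\xi_\chi}^2\,\E_z\chi(z),
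\]
where $\chi$ runs over the normalized irreducible characters of $C(h)$. The trivial component of $\xi$ vanishes by the definition of $F_1$. For any other $\chi$, the mean $\E_z\chi(z)$ is a product over $\gamma$ of numbers in $[0,1]$, and Lemma \ref{L:gl}(b) applies to at least one factor. Using \eqref{E:type}, we get
\[
\norm{F_1}_\square^4\leq Kk^4(1-n^{-\kappa}/3)^{\lfloor k/(4n^2)\rfloor}=e^{-\Omega(n^7)} .
\]

\emph{The functions $F_2$ and $F_3$.} By convexity,
\[
\norm{F_2}_\square^4\leq\E_{g,g',g'',v',v''}\norm{\E_v\,\xi(v)^*\xi'(v)}_2^2,
\]
where $\xi(v)=F_2(v^{-1}\diag(h)v')$ and $\xi'(v)=F_2(v^{-1}\diag(h')v'')$, with $h=g^{-1}g'$ and $h'=g^{-1}g''$. The summand is zero unless $h$ and $h'$ have the chosen type. In that case $\xi$ has mean zero and is invariant under left translation by $C(h)$. Likewise $\xi'$ is invariant under $H=\GL(W_1(h'))$, where $1$ is the identity of $\Gamma/\langle J\rangle$.

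Each coordinate lies in $W_\gamma(h)\cap W_1(h')$ with probability at least $n^{-3}$. So except with probability $n^2e^{-k/(8n^3)}$, all these intersections have dimension at least $k/(2n^3)$. Lemma \ref{L:gl}(a) then gives
\[
\norm{\E_v\,\xi^*\xi'}_2=\norm{\E_v\,(P_H\xi)^*\xi'}_2\leq Kk^63^{-k/(4n^3)} .
\]
Hence $\norm{F_2}_\square^4=e^{-\Omega(n^6)}$. Finally, $F_3(v^{-1}\diag(h)v')$ has mean zero and is $C(h)$-invariant as a function of $v'$. The same argument, with the other formula for $\norm{\cdot}_\square$, gives $\norm{F_3}_\square^4=e^{-\Omega(n^6)}$.
\end{proof}

\subsection{One message}
Let $\mu$ be the uniform distribution on the inputs $x\in\mcA^{3n}$ which satisfy $a_i^{-1}b_j\in Y$ for all $i,j$. By two applications of Jensen's inequality, these inputs have density
\[
\beta\geq\omega^{2n^2}=e^{-O(n^4\log n)}
\]
in $\mcA^{3n}$. In this subsection $x$ has distribution $\mu$, $p=\lceil n^{1/6}\rceil$, and $dn^k<\Delta$.

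\begin{lemma}\label{L:decouple}
Fix $i,j$, and let $w$ consist of the entries of $x$ other than $a_i$ and $b_j$. Let $D=D(a_i^{-1}b_j,w)$ and $D'=D'(b_j,w)$ be self-adjoint contractions in $M_d$, where $D(\cdot,w)$ has mean zero on $Y$ for each $w$. Then
\[
\norm{\E[DD'\mid a_i,w]}_p\leq n^{-2}\qquad\text{and}\qquad\norm{\E[D\mid b_j,w]}_p\leq n^{-2}.
\]
\end{lemma}
\begin{proof}
Extend $D$ by zero outside $Y$. The indicator of the support of $\mu$ factors as $1_Y(a_i^{-1}b_j)\,\iota(b_j,w)\,\iota'(a_i,w)$, with $\iota,\iota'$ taking values in $\{0,1\}$. Passing to uniform averages, we get
\[
\norm{\E[DD'\mid a_i,w]}_1\leq\beta^{-1}\,\E_w\E_{a_i}\norm{\E_{b_j}D\,\iota D'}_1 .
\]
Fix $w$. The average over $a_i$ is at most the Schatten $2$-norm of the product of the block matrix of $D$ with the column $|\mcA|^{-1/2}(\iota D')_{b_j}$. This column has Schatten $4$-norm at most $1$. By H\"older's inequality and Lemma \ref{L:label}, the left side is at most $2^{-n^5}/\beta\leq n^{-2p}$. Since $\norm{X}_p^p\leq\norm{X}_1$ for contractions, the first bound follows. The second is symmetric.
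\end{proof}

Given self-adjoint contractions $F_t(y)$, for $t\in[n]$ and $y\in Y^n$, define
\begin{equation}\label{E:Z}
Z(x)=\frac1n\sum_{t=1}^n\Big(F_t(y^t(x))-\E_{y\in Y^n}F_t(y)\Big).
\end{equation}
To bound $Z$ we use the non-commutative Burkholder inequalities of Junge and Xu \cite{JX03}, with the constants from \cite{Ra07}. For self-adjoint martingale differences $X_j$ and $p\geq2$, they say that
\begin{align}
\Big\|\sum X_j\Big\|_p&\leq Kp\Big(\Big\|\sum\E_{j-1}X_j^2\Big\|_{p/2}^{1/2}+\Big(\sum\norm{X_j}_p^p\Big)^{1/p}\Big),\label{E:upper}\\
\Big\|\sum\E_{j-1}X_j^2\Big\|_{p/2}^{1/2}&\leq Kp\,\Big\|\sum X_j\Big\|_p .\label{E:lower}
\end{align}

\begin{lemma}\label{L:moment}
If the $F_t$ take values in $M_d$, then $\norm{Z}_p\leq Kn^{-1/6}$.
\end{lemma}
\begin{proof}
Expand $F_t(y)-\E F_t=\sum_jD_{tj}(y_1,\ldots,y_j)$ into martingale differences for the uniform measure on $Y^n$. Then $\norm{D_{tj}}_\infty\leq2$, and $D_{tj}$ has mean zero in $y_j$. From now on we evaluate $D_{tj}$ at $y^t(x)$. It then depends only on $a_1,\ldots,a_{j+t}$ and $b_1,\ldots,b_j$, and it involves $a_{j+t}$ and $b_j$ only through the last label.

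Let $\E_j$ be the conditional expectation, under $\mu$, given all the $a_i$ and $b_1,\ldots,b_j$. If $t<t'$, then $D_{tj}$ does not involve $a_{j+t'}$. So Lemma \ref{L:decouple}, the tower property, and taking adjoints give
\begin{equation}\label{E:cross}
\norm{\E_{j-1}D_{tj}}_p\leq2n^{-2},\qquad\norm{\E_{j-1}(D_{t'j}D_{tj})}_p\leq4n^{-2}\quad(t\neq t').
\end{equation}
Put $\tilde D_{tj}=D_{tj}-\E_{j-1}D_{tj}$ and $X_j=\frac1n\sum_t\tilde D_{tj}$. These are martingale differences in $j$, and $\|Z-\sum_jX_j\|_p\leq2/n$.

For each $t$ we have $\|\sum_j\tilde D_{tj}\|_p\leq4$. So \eqref{E:lower} gives $\|\sum_j\E_{j-1}\tilde D_{tj}^2\|_{p/2}=O(p^2)$. By \eqref{E:cross}, $\|\E_{j-1}(\tilde D_{t'j}\tilde D_{tj})\|_{p/2}\leq8n^{-2}$ for $t\neq t'$. Expanding the square,
\[
\Big\|\sum_j\E_{j-1}X_j^2\Big\|_{p/2}=O(p^2/n).
\]

Next fix $j$, and use the filtration in $t$ generated by all the $b$'s and $a_1,\ldots,a_{j+t}$. By the second bound of Lemma \ref{L:decouple}, each $D_{tj}$ is within $2n^{-2}$ in $\norm{\cdot}_p$ of a martingale difference bounded by $4$. So \eqref{E:upper} gives $\|\sum_tD_{tj}\|_p=O(p\sqrt n)$, and hence $\norm{X_j}_p=O(p/\sqrt n)$. As $n^{1/p}\leq2$, applying \eqref{E:upper} to the $X_j$ gives $\norm{Z}_p=O(p^2/\sqrt n)$.
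\end{proof}

The shared state need not be maximally entangled. We deal with this by cutting the spectrum of Bob's state into windows, which is similar in spirit to \cite{CH19}.

\begin{lemma}\label{L:oneway}
Let $\sigma$ be a density matrix of rank at most $d$, and let $\rho_x$ be density matrices with $\rho_x\leq2^B\sigma$, where $B\geq1$. For any self-adjoint contractions $F_t(y)$ on the same space, $\E_x|\tr(\rho_xZ(x))|\leq KBn^{-1/6}$.
\end{lemma}
\begin{proof}
We may assume that $B\leq p/2$, and compress everything to the support of $\sigma$. Write $\rho=\rho_x$. For a contraction $M$, the entire function $\tr(\sigma^z\rho\sigma^{-z}M)$ is bounded by $1$ on $\operatorname{Re}z=0$, and by $2^B$ on $\operatorname{Re}z=\pm1/2$. By the three lines theorem, it is bounded by $2$ for $|\operatorname{Re}z|\leq1/(2B)$. Cauchy's estimate then shows that $\sigma^{is}\rho\sigma^{-is}$ is within $4B|s|$ of $\rho$ in trace norm.

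Let $\phi(u)=\sqrt{4/p}\,\sin(2\pi u/p)$ on $[0,p/2]$, and zero elsewhere. Put $\rho^u=\phi(\ln\sigma-u)\,\rho\,\phi(\ln\sigma-u)$. By Plancherel's theorem,
\[
\int\rho^u\,du=\int\sigma^{is}\rho\,\sigma^{-is}\,|\hat\phi(s)|^2ds,
\]
where $|\hat\phi|^2$ is a probability density with second moment $(2\pi/p)^2$. So $\int\rho^udu$ is a density matrix within $8\pi B/p$ of $\rho$ in trace norm.

Let $P_u$ be the spectral projection of $\ln\sigma$ for $[u,u+p/2]$, and let $w_u=\tr(P_u\sigma)$. Then $\int w_u\,du=p/2$ and $w_u\geq e^u\tr P_u$. When $P_u\neq0$, this gives
\[
\rho^u\leq2^B\,\frac4p\,e^{u+p/2}P_u\leq\frac4p\,e^p\,w_u\,\frac{P_u}{\tr P_u}.
\]
The compression $P_uZP_u$ is again of the form \eqref{E:Z}, in dimension at most $d$. Set $\eta=e^2Kn^{-1/6}$, with $K$ from Lemma \ref{L:moment}. Since $|z|\leq\eta+2(|z|/\eta)^p$ for $|z|\leq2$, that lemma yields
\[
\E_x|\tr(\rho^u_xZ(x))|\leq\eta\,\E_x\tr\rho^u_x+\frac8p\,e^{-p}w_u .
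\]
Integrating over $u$, the total is at most $\eta+4e^{-p}+16\pi B/p$.
\end{proof}

\subsection{Interaction}
The last step uses Uhlmann's theorem to switch one of Bob's tests, as in round elimination \cite{KNTZ07}. The usual information bound controls the error only when the test is independent of $x$. Lemma \ref{L:oneway} transfers that bound to a matching test.

\begin{proof}[Proof of Proposition \ref{P:lower}]
In the \emph{null} distribution, $x\sim\mu$ and Bob's tests $T_1,\ldots,T_n$ are independent and uniform. In the \emph{planted} distribution, we replace $T_I$ by $(t,y^t(x))$, for uniform $I,t\in[n]$. As $|Y|\geq|L|$, the promise holds in both cases except with probability $n^2/|L|$, and $f_{S,n}$ equals $0$ and $1$ respectively. So given a protocol, we can fix its public randomness so that the two acceptance probabilities differ by at least $1/4$.

At the cost of a constant factor, we may assume the protocol has the following form. It starts from a pure state of Schmidt rank at most $2^E$, and has $r$ rounds. In round $j$, Alice applies a unitary $A_j$ to her workspace and a message qubit, and sends the qubit. Bob then applies a unitary $B_j$ to his workspace and the qubit, and returns it. These unitaries are controlled by the inputs, and Alice measures the output at the end. We may assume that $r\leq n$.

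At all times, the reduced state of either player is at most $4^r\sigma$, for a density matrix $\sigma$ of rank at most $4^r2^E$ which does not depend on the other player's input. This follows by induction. When a qubit $M$ is received, use $\rho_{BM}\leq4\rho_B\otimes\frac12 1_M$. When it is sent, take a partial trace. Each of these steps at most doubles the rank. Since $4^r2^En^k\leq2^{E+N}<\Delta$, Lemma \ref{L:oneway} applies to Bob's state with $B=2r$.

Let $\nu=(I,T_1,\ldots,T_{I-1})$. For each value of $\nu$, consider the run in which Bob holds $T_I,\ldots,T_n$ in uniform superposition, and let $\Phi_j(x)$ be its state after round $j$. Let $\Psi_j(x,T)$ be the state when, instead, the register for $T_I$ starts in the basis state $T$.

Suppose Alice holds $x$ in superposition, with amplitudes $\sqrt{\mu(x)}$. By the previous paragraph, her side has mutual information at most $r\ln4$ with Bob's uniformly random input. By the chain rule, her information about $T_I$ given $\nu$ is at most $\eps:=r\ln4/n$. Two states with relative entropy $s$ have purifications at squared distance at most $s$. So Uhlmann's theorem gives unitaries $V_j=V_j(\nu,T)$, acting on Bob's registers but not on the message qubit, such that the vectors
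\[
R_j=\Psi_j(x,T)-V_j\Phi_j(x)
\]
satisfy $\E_{\rm null}\norm{R_j}^2\leq\eps$. We can take $R_0=0$. Since $V_{j-1}$ commutes with $A_j$,
\[
R_j=B_jA_jR_{j-1}+R'_j,\qquad\text{where } R'_j=(B_jV_{j-1}-V_jB_j)A_j\Phi_{j-1}(x).
\]
In particular $\E_{\rm null}\|R'_j\|^2\leq4\eps$.

Now $\|R'_j\|^2=4\tr(\rho_xF_t(y))$, where $T=(t,y)$, the state $\rho_x$ is Bob's part of $A_j\Phi_{j-1}(x)$, and $F_t(y)=\frac14|B_jV_{j-1}-V_jB_j|^2$. For fixed $\nu$, the state $\rho_x$ does not depend on $T$, and the contraction $F_t(y)$ does not depend on $x$. By Lemma \ref{L:oneway},
\[
\E_{\rm planted}\|R'_j\|^2\leq4\eps+O(rn^{-1/6})=O(rn^{-1/6}).
\]
Summing over the rounds gives $\E_{\rm planted}\norm{R_r}=O(r^{3/2}n^{-1/12})$.

The unitary $V_r$ does not affect Alice's measurement. On average, she accepts $\Phi_r(x)$ with the null acceptance probability, and $\Psi_r(x,(t,y^t(x)))$ with the planted one. These therefore differ by at most $2\E_{\rm planted}\norm{R_r}$. Hence $r^{3/2}n^{-1/12}=\Omega(1)$.
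\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Take $\Gamma=\Gamma_m$, $S=S_m$, and $n=m^{K_1}$, and let $f=f_{S,n}$. Then $N=k^3$ is a fixed power of $m$. Since $\Gamma_m$ is finite, Lemma \ref{L:upper} gives $Q^*(f)=O(\log^2N)$. By Propositions \ref{P:profile} and \ref{P:lower}, $Q(f;E)=\Omega(n^{1/18})$ whenever $E<2^m-N$. The theorem follows for small $\alpha$ and large $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:main}]
Let $\Gamma_0$ be a countable non-hyperlinear group. It has an element $w\neq1$ which is killed by every homomorphism to the unitary group of a tracial ultraproduct of matrix algebras. Replacing $\Gamma_0$ by $\Gamma_0*\Z$, and $w$ by its commutator with the new generator, we may assume that $w$ has infinite order. Following \cite{Sl18}, form the HNN extension
\[
\Gamma=\big\langle\Gamma_0\times\langle J\rangle,\ s\ :\ [s,J]=1,\ sws^{-1}=Jw\big\rangle,\qquad \langle J\rangle\cong\Z/2 .
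\]
Then $J$ is central of order two, and is killed by every such homomorphism of $\Gamma$. If $\Delta(S,1/n)$ were finite for all admissible $S$ and all $n$, an ultraproduct over an exhaustion of $\Gamma$ would give a homomorphism with $J\mapsto-1$. So there is an $S$ with $\Delta(S,1/n)=\infty$ for all large $n$. Lemma \ref{L:upper} and Proposition \ref{P:lower} now give the two bounds for $f_{S,n}$.
\end{proof}

Infinite-dimensional tensor-product states do not help in Corollary \ref{C:main}, since they can be approximated by states of finite Schmidt rank. Both of our results concern partial functions, and the protocol of Lemma \ref{L:upper} relies on the promise, because it cannot detect a test with a single wrong label. We do not know whether either result holds for total functions.

\end{document}
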